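\documentclass[twocolumn,prl,a4paper]{revtex4}
\usepackage{amsthm}
\usepackage{bbm}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Optimal bipartite Bell violations in dimension, outputs and inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the largest quantum violation of a bipartite Bell inequality grows with each of the three parameters of a Bell test. It is of order $n/\log n$ for local Hilbert space dimension $n$, of order $n/\sqrt{\log n}$ for measurements with $n$ outputs, and equal to $n+O(1)$ for $n$ inputs per party. The previous lower bounds were $n/\log^2 n$ in the first two cases and $\sqrt n/\log n$ in the third. As applications, isotropic states become Bell nonlocal at a visibility of order $\log n/n$, and the critical detection efficiency for $n$ inputs is exactly $2/(n+1)$. We also discuss dimension estimates and communication complexity.
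\end{abstract}

\maketitle

Measurements on entangled systems produce correlations that no local hidden variable model reproduces \cite{Bell}. The size of the discrepancy matters in practice. It governs how much noise a Bell test tolerates, what the test reveals about the dimension of the systems, and how much communication a classical simulation needs \cite{review}.

Junge, Palazuelos, P\'erez-Garc\'{\i}a, Villanueva and Wolf \cite{JPPVW,CMP2} expressed this size as a ratio of two tensor norms. They obtained violations of order $\sqrt n/\log^2n$ with dimension $n$ and $n+1$ outputs. Buhrman, Regev, Scarpa and de Wolf \cite{BRSW} raised this to $n/\log^2 n$ by means of the Khot--Vishnoi game \cite{KV}, and asked whether the logarithms can be removed. In terms of the number of inputs, a quadratic gap has separated the lower and upper bounds \cite{JP,randomsurvey,PV}.

In this letter we find the order of the largest violation in all three parameters. For the dimension, we give the noise parameter of the Khot--Vishnoi game an imaginary value. The resulting Bell inequality has coefficients of both signs, and its local bound follows from the discrete inequality behind Beckner's sharp Hausdorff--Young theorem \cite{Beckner}. For the outputs, we combine this idea with measurements of high rank. For the inputs, we place a Hardy paradox on every cycle of the graph of input pairs.

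The construction for the dimension is given in the main text. The other two, with their matching upper bounds, are proved in the appendices. Logarithms are natural unless a base is indicated.

\subsection{Bell Inequalities}

Alice and Bob receive inputs $x,y\in\{1,\dots,N\}$ and return outputs $a,b\in\{1,\dots,M\}$ according to a distribution $P(a,b|x,y)$. The set $\Lc$ of local hidden variable (LHV) distributions is the convex hull of the deterministic ones, in which $a$ is a function of $x$ and $b$ is a function of $y$. A distribution is quantum if
\[
Q(a,b|x,y)=\tr\big(\rho\,E^x_a\otimes F^y_b\big)
\]
for a state $\rho$ and POVMs on finite-dimensional spaces. Its marginals are denoted by $Q_A$ and $Q_B$.

A Bell inequality is given by a real array $T$. We write
\begin{align*}
\langle T,P\rangle&=\sum_{a,b,x,y}T^{a,b}_{x,y}\,P(a,b|x,y),\\
\omega(T)&=\max_{P\in\Lc}|\langle T,P\rangle| .
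\end{align*}
Following \cite{JPPVW}, the maximum violation of $Q$ is
\[
\nu(Q)=\sup_{T:\ \omega(T)>0}\frac{|\langle T,Q\rangle|}{\omega(T)} .
\]
In particular, if $Q=\sum_jc_jP_j$ with $P_j\in\Lc$ and $c_j\in\R$, then $\nu(Q)\le\sum_j|c_j|$.

We study the suprema $\nu_{\rm dim}(n)$, $\nu_{\rm out}(n)$ and $\nu_{\rm in}(n)$ of $\nu(Q)$ over the quantum distributions with, respectively, local dimensions at most $n$, at most $n$ outputs, and at most $n$ inputs. In each case the other two parameters are free.

\subsection{The mathematical tool: Imaginary noise}

Give $\{\pm1\}^m$ the uniform measure and expand functions as $f=\sum_S\hat f(S)\chi_S$, where $\chi_S(a)=\prod_{j\in S}a_j$. The noise operator with parameter $z\in\C$ is
\[
U_zf=\sum_Sz^{|S|}\hat f(S)\chi_S .
\]
For $1<p\le2$ and $1/p+1/p'=1$, Beckner \cite{Beckner} proved that $\|U_zf\|_{p'}\le\|f\|_p$ when $z=i\sqrt{p-1}$, for every $m$. By H\"older's inequality, real functions $f,g$ then satisfy
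\begin{equation}\label{eq:beckner}
\Big|\sum_S(i\eps)^{|S|}\hat f(S)\hat g(S)\Big|\le\|f\|_p\|g\|_p,\quad p=1+\eps^2 .
\end{equation}
For real $z$ the same inequality requires $|z|\le p-1$. When $p$ is close to $1$, the imaginary direction therefore allows a much larger $|z|$, and this is the source of the improvement.

Let $n\geq2$ be a power of two, and fix
\begin{equation}\label{eq:eps}
\eps^2=\frac1{2\log n},\quad\text{so that}\quad n^{1-2/p}\le n^{-1+2\eps^2}=\frac en .
\end{equation}
We use the inputs, outputs and measurements of the Khot--Vishnoi game \cite{KV,BRSW}. Let $H\subset\{\pm1\}^n$ be the set of rows of the Sylvester--Hadamard matrix. It consists of $n$ orthogonal vectors and is a group under entrywise multiplication. The inputs are the $2^n/n$ cosets of $H$, and the outputs for a coset are its $n$ elements. For $a\in x$ and $b\in y$ we define
\begin{equation}\label{eq:T}
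T^{a,b}_{x,y}=\frac n{4^n}\,\re\prod_{j=1}^n(1+i\eps a_jb_j).
\end{equation}
Up to a positive constant this is $\cos(\theta\,a\cdot b)$, with $\tan\theta=\eps$.

A deterministic strategy selects one element from each coset. Let $f$ and $g$ be the indicator functions of the sets selected by Alice and Bob, so that $\|f\|_p=\|g\|_p=n^{-1/p}$. Expanding the product in (\ref{eq:T}), the value of this strategy is $n\re\sum_S(i\eps)^{|S|}\hat f(S)\hat g(S)$. Hence (\ref{eq:beckner}) and (\ref{eq:eps}) give
\begin{equation}\label{eq:local}
\omega(T)\le e/n .
\end{equation}
The bound remains true if the parties have an additional output whose coefficients are zero, since this only shrinks the selected sets.

Now let the parties share the maximally entangled state $\psi_n=n^{-1/2}\sum_j|jj\rangle$. On input $x$, each measures in the orthonormal basis $\{a/\sqrt n:a\in x\}$. Then $Q(a,b|x,y)=(a\cdot b)^2/n^3$. Writing $c_j=a_jb_j$, which are independent uniform signs when $a,b$ are uniform, we get
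\begin{align}
\langle T,Q\rangle&=\frac1{n^2}\sum_{k,l}\re\,\E\Big[c_kc_l\prod_j(1+i\eps c_j)\Big]\nonumber\\
&=\frac{1-\eps^2(n-1)}{n}.\label{eq:qvalue}
\end{align}
Comparison with (\ref{eq:local}) yields
\begin{equation}\label{eq:dimlower}
\nu(Q)\ge\frac1e\Big(\frac{n-1}{2\log n}-1\Big).
\end{equation}

\subsection{The applications: Optimal violations}

The estimate (\ref{eq:dimlower}) is the first of three sharp lower bounds.

\begin{thm}\label{main}
The largest bipartite Bell violations satisfy
\begin{align*}
{\rm(i)}\quad&\nu_{\rm dim}(n)=\Theta\Big(\frac n{\log n}\Big),\\
{\rm(ii)}\quad&\nu_{\rm out}(n)=\Theta\Big(\frac n{\sqrt{\log n}}\Big),\\
{\rm(iii)}\quad&\Big|\nu_{\rm in}(n)-\frac{2n^2}{2n-1}\Big|\le1\quad\text{for all }n\ge2 .
\end{align*}
The order in {\rm(i)} is attained by projective measurements with at most $n$ outputs on a maximally entangled state. The order in {\rm(ii)} is attained on a maximally entangled state of dimension at most $n^4$.
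\end{thm}

The lower bound in (i) is (\ref{eq:dimlower}), applied to the largest power of two not exceeding $n$. The upper bound in (i) follows from two known results. Let $\Phi_t(E)=tE+(1-t)\tr(E)\1/n$ and
\[
t_n=\frac1{n-1}\sum_{j=2}^n\frac1j\sim\frac{\log n}n .
\]
First, the images under $\Phi_{t_n}$ of all projective measurements on $\C^n$ are jointly measurable \cite{Almeida,Wiseman,Uola}. Second, $\Phi_{0.02}$ maps every POVM on $\C^n$ to a mixture of post-processed projective measurements \cite[Result 2]{KO}. Applying $\Phi_t$ with $t=0.02\,t_n$ to Alice's POVMs thus makes them jointly measurable, and the resulting distribution is local. That distribution is $tQ+(1-t)P$ with $P$ a product distribution, so $\nu(Q)\le2/t-1$. For projective measurements one can take $t=t_n$, so (\ref{eq:dimlower}) is asymptotically within a factor $4e$ of the optimum for them.

Part (ii) is proved in Appendices A and B. Part (iii) is proved in Appendix C, and its lower bound comes from the following game.

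\begin{prop}\label{game}
For every $N\ge2$ and $\delta>0$ there is a game with $N$ inputs per party and finitely many outputs such that:

{\rm(a)} some quantum strategy wins with probability at least $1-\delta$ on every pair of inputs;

{\rm(b)} for every deterministic strategy, the pairs on which it wins form a forest in the complete bipartite graph $K_{N,N}$.
\end{prop}

For uniform inputs, the classical value of this game is at most $(2N-1)/N^2$, while its quantum value is arbitrarily close to one.

\subsubsection{Prior bipartite unbounded violations}

After the bound $\sqrt n/\log^2n$ of \cite{JPPVW,CMP2}, Junge and Palazuelos \cite{JP} obtained $\sqrt n/\log n$ with all three parameters of order $n$; see also \cite{Regev}. To our knowledge this was the best lower bound on $\nu_{\rm in}(n)$. The best lower bound on $\nu_{\rm dim}(n)$ and $\nu_{\rm out}(n)$ was the $n/\log^2n$ of \cite{BRSW}, which comes from real noise of strength $1/\log n$.

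All three quantities were known to be $O(n)$ \cite{CMP2,JP,PV}. Palazuelos \cite{Palazuelos} showed that the maximally entangled state of dimension $n$ gives at most $O(n/\sqrt{\log n})$, and he derived $O(n/\log n)$ for projective measurements on it from \cite{Almeida}. The work of Kotowski and Oszmaniec \cite{KO} extends the latter bound as explained above.

The new statements in Theorem~\ref{main} are therefore the three lower bounds, the upper bound in (ii), and the constant in the upper bound of (iii). A game as in Proposition~\ref{game} was known for $N=2$ \cite{Zohren}.

\subsubsection{Resistance to noise}

Let $\pi(Q)$ be the largest $\pi\le 1$ for which $\pi Q+(1-\pi)P$ is local for some $P\in\Lc$. It is shown in \cite{JPPVW,CMP2} that $\pi(Q)=2/(\nu(Q)+1)$. By Theorem~\ref{main}, the infimum of $\pi(Q)$ is of order $\log n/n$ in dimension $n$, of order $\sqrt{\log n}/n$ with $n$ outputs, and asymptotic to $2/n$ with $n$ inputs.

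The constructions also settle two questions about specific kinds of noise. The first concerns the isotropic states
\[
\rho_v=v|\psi_d\rangle\langle\psi_d|+(1-v)\1/d^2 .
\]
They are local for all projective measurements when $v\le t_d$ \cite{Almeida}, and for all POVMs up to a constant multiple of $t_d$ \cite{KO}. The Khot--Vishnoi game detects their nonlocality at visibilities of order $\log^2d/d$ \cite{Palazuelos}.

\begin{cor}
The critical visibility for Bell nonlocality of $\rho_v$ is $\Theta(\log d/d)$, both for projective measurements and for POVMs. If $d$ is a power of two, $\rho_v$ is nonlocal whenever $v>2(1+e)\log d/(d-1)$.
\end{cor}

\begin{proof}
Let $n$ be the largest power of two with $n\le d$. Use the bases above on $\C^n\subset\C^d$, and let the orthogonal complement be an additional output with zero coefficients. The coefficients (\ref{eq:T}) add up to $n$. By (\ref{eq:qvalue}), the value of $T$ on $\rho_v$ is
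\[
v\,\frac{1-\eps^2(n-1)}d+(1-v)\frac n{d^2}\le\frac{1-v\eps^2(n-1)}d .
\]
This is below $-e/n$ once $v>2(1+ed/n)\log n/(n-1)$, and $d/n<2$.
\end{proof}

The second question concerns the detection loophole. Suppose that each detector fires independently with probability $\eta$, and that failure to fire is recorded as a separate output. Massar and Pironio \cite{MP} gave an LHV model for every bipartite experiment with $N$ inputs per party and $\eta\le2/(N+1)$. Their bound is tight for $N=2$ \cite{Eberhard}, and Cao and Peng \cite{CaoPeng} showed that it is tight for every $N$ if arbitrary no-signalling distributions are allowed. Quantum distributions are already enough.

\begin{cor}
For every $N\ge2$ and $\eta>2/(N+1)$, there is a quantum distribution with $N$ inputs per party that remains nonlocal at detection efficiency $\eta$.
\end{cor}

\begin{proof}
Take the game of Proposition~\ref{game}. For a deterministic strategy, let $s$ and $t$ be the numbers of inputs on which Alice's and Bob's detectors fire. Let $\lambda$ be the number of input pairs on which both fire and the game is lost. Then
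\[
st-\frac N{N+1}(s+t)-N^2\lambda\le0 .
\]
Indeed, if $s,t\ge2$ the firing pairs contain a $4$-cycle, so $\lambda\ge1$. If $s=1$ the first two terms add up to $(t-N)/(N+1)\le0$. The case $t=1$ is symmetric, and $st=0$ is trivial.

The quantities $st$, $s+t$ and $\lambda$ are sums of probabilities, so this is a Bell inequality. The quantum strategy gives the left side a value of at least $N^2\eta\big(\eta-\frac2{N+1}\big)-N^4\delta$, which is positive for small $\delta$.
\end{proof}

\subsubsection{Bounds for the Hilbert space dimension}

A Bell violation bounds the dimension of the measured systems from below \cite{Brunner,JPPVW}. By Theorem~\ref{main}(i), the least dimension in which a violation $V$ can occur is $\Theta(V\log V)$. The inequalities (\ref{eq:T}) are explicit dimension witnesses with this resolution: there is a universal constant $C$ such that, for $n\ge Cd$, the absolute value of (\ref{eq:qvalue}) cannot be reached in dimension $d$. The bounds of \cite{BRSW} give the same conclusion only when $n/d$ grows with $d$.

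\subsubsection{Communication complexity}

Large violations imply lower bounds on the communication needed to simulate a distribution classically \cite{DKLR,JPPVW}. With shared randomness, every quantum distribution with $N$ inputs can be simulated using $\lceil\log_2N\rceil$ bits, since Alice can send her input. Proposition~\ref{game} shows that this is optimal up to an additive constant, even if large errors and two-way communication are allowed.

A deterministic protocol with $c$ bits partitions the input pairs into at most $2^c$ rectangles. On each rectangle it acts as a deterministic local strategy, so it wins on at most $2N-1$ pairs there. By averaging, any randomized protocol that wins with probability at least $1/2$ on uniform inputs has $2^c(2N-1)\ge N^2/2$. Hence $c\ge\log_2N-2$.

\section{Conclusion}

The largest bipartite Bell violation is now known up to a constant factor as a function of the dimension and of the number of outputs, and up to an additive constant as a function of the number of inputs. The three growth rates are different. Each is reached by its own construction, in which some of the other parameters are very large. We leave open how large a violation can be when all three parameters are of order $n$. We also leave open whether the orders in (i) and (ii) can be reached by inequalities with nonnegative coefficients.

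\section{Appendix A: Lower bound for the outputs}

For rank-one measurements the quantum value (\ref{eq:qvalue}) is quadratic in $\eps$, because a projector is quadratic in the signs. We make it linear in $\eps$ by adding many rank-one terms and counting each term as a single variable. Beckner's inequality then applies through an invariance principle. We prove the version needed by the replacement method of Mossel, O'Donnell and Oleszkiewicz \cite{MOO}.

\emph{The inequality.} Let $n,H,\eps,p$ be as in the main text, and put $r=n^3$ and $D=nr$. Let $G$ be the set of $D\times r$ sign matrices. View $a\in G$ as a stack of $n$ square blocks $a_1,\dots,a_n$, and let $h\in H$ act by $a_s\mapsto h_sa_s$. The inputs are the orbits of this action. The outputs for an orbit are its $n$ elements, together with one additional output whose coefficients are zero.

For a set $S$ of matrix positions, let $S_j$ be its part in column $j$, and let $c(S)$ be the number of nonempty $S_j$. Let $\Sigma f$ be the average of $f:G\to\R$ over all permutations of the columns. Define
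\[
B(f,g)=n\sum_S\frac{\im\,(i\eps)^{c(S)}}{4^{|S|}}\,\widehat{\Sigma f}(S)\,\widehat{\Sigma g}(S),
\]
and set $T^{a,b}_{x,y}=B(1_{\{a\}},1_{\{b\}})$ for $a\in x$, $b\in y$.

\emph{The local bound.} A deterministic strategy has value $B(f,g)$, where $f,g$ are indicator functions of mean at most $1/n$. Put $F=U_{1/2}\Sigma f$. Since $U_{1/2}$ and $\Sigma$ are averaging operators,
\[
F\ge0,\qquad\E F\le1/n,\qquad\|F\|_2^2\le1/n .
\]
Introduce a new independent uniform sign $\xi_{j,R}$ for each column $j$ and each nonempty set $R$ of positions in it. Define
\[
\tilde F=\sum_S\hat F(S)\prod_{j:\,S_j\ne\emptyset}\xi_{j,S_j}.
\]
Distinct sets $S$ give distinct monomials, of degree $c(S)$. Thus $\tilde F$ has the same mean and the same $L_2$ norm as $F$.

\begin{lem}\label{inv}
$\|\tilde F\|_p^p\le3/n$.
\end{lem}

\begin{proof}
Let $\Psi(t)=\max(-t,0)^3$, so that $\E\Psi(F)=0$. The function $\Psi''$ is $6$-Lipschitz, so the second-order Taylor expansion of $\Psi(t+h)$ has error at most $|h|^3$.

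Let $F_j$ be obtained from $F$ by making the replacement $\chi_{S_k}\mapsto\xi_{k,S_k}$ only in the columns $k\le j$. Then $F_0=F$ and $F_r=\tilde F$. Write $F_{j-1}=A+Z$ and $F_j=A+\tilde Z$, where $A$ collects the terms with $S_j=\emptyset$. Conditionally on the variables of all other columns, $A$ is constant, and $Z,\tilde Z$ have mean zero and equal second moments. Therefore
\[
|\E\Psi(F_j)-\E\Psi(F_{j-1})|\le\|Z\|_3^3+\|\tilde Z\|_3^3 .
\]
Bonami's inequality \cite{Bonami} states that $\|u\|_3^2\le\sum_S2^{|S|}\hat u(S)^2$ for every real function $u$ of independent uniform signs. In both $Z$ and $\tilde Z$, the monomial arising from $S$ has degree at most $|S|$. So $\|Z\|_3^2$ and $\|\tilde Z\|_3^2$ are at most
\[
\sum_{S:\,S_j\ne\emptyset}\frac{\widehat{\Sigma f}(S)^2}{2^{|S|}}
=\frac1r\sum_S\frac{c(S)}{2^{|S|}}\widehat{\Sigma f}(S)^2\le\frac1{2rn}.
\]
The equality uses the symmetry of $\Sigma f$ under column permutations. The inequality uses $c(S)\le|S|\le2^{|S|-1}$.

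Summing over $j$ gives $\E\Psi(\tilde F)\le2r(2rn)^{-3/2}\le n^{-3}$. The negative part of $\tilde F$ thus has mean at most $1/n$, and $\|\tilde F\|_1\le3/n$. By H\"older's inequality,
\[
\|\tilde F\|_p^p\le\|\tilde F\|_1^{2-p}\,\|\tilde F\|_2^{2(p-1)}\le3/n .\qedhere
\]
\end{proof}

Construct $\tilde F'$ from $g$ in the same way. Then $B(f,g)/n$ is the imaginary part of the sum in (\ref{eq:beckner}) for the pair $\tilde F,\tilde F'$, viewed as functions of $\xi$. Lemma~\ref{inv} and (\ref{eq:eps}) give
\begin{equation}\label{eq:outlocal}
\omega(T)\le n\,(3/n)^{2/p}\le9e/n .
\end{equation}

\emph{The quantum value.} Let $W(a)=aa^{\sf T}\ge0$, a $D\times D$ matrix. Since $\sum_{h\in H}h_sh_{s'}=n\delta_{ss'}$, for an orbit $x$ with representative $a$ we have
\[
\sum_{a'\in x}W(a')=n\bigoplus_{s=1}^na_sa_s^{\sf T}.
\]
Call $a$ good if every block has operator norm $\|a_s\|\le8\sqrt r$. This property depends only on the orbit. Let $W'(a)=W(a)$ for good $a$, and $W'(a)=0$ otherwise. The operators $E_a=W'(a)/(64D)$ then satisfy $\sum_{a\in x}E_a\le\1$, and the additional output completes them to a POVM.

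Almost all matrices are good. The unit sphere of $\R^r$ has a $\frac14$-net of size at most $9^r$, and $\|a_s\|\le2\max\langle u,a_sv\rangle$ with $u,v$ in the net \cite{Vershynin}. Hoeffding's inequality gives $\Pr[\langle u,a_sv\rangle>4\sqrt r]\le e^{-8r}$. The fraction $\beta$ of matrices that are not good therefore satisfies
\[
\beta\le n\,81^re^{-8r}\le ne^{-3r}.
\]

Let both parties use these POVMs on $\psi_D$. The matrices $E_a$ are real, so $Q(a,b|x,y)=D^{-1}\sum_{k,l}(E_a)_{kl}(E_b)_{kl}$, and
\[
\langle T,Q\rangle=\frac1{2^{12}D^3}\sum_{k,l=1}^DB(W'_{kl},W'_{kl}).
\]
For $k\ne l$, the function $W_{kl}(a)=\sum_ja_{kj}a_{lj}$ is invariant under column permutations. It is a sum of $r$ characters, each with $|S|=2$ and $c(S)=1$. Hence $B(W_{kl},W_{kl})=nr\eps/16=D\eps/16$. The functions $W_{kk}$ are constant and contribute zero.

We also have $|B(f,g)|\le n\eps\|f\|_2\|g\|_2$ and $|W_{kl}|\le r$. Replacing $W_{kl}$ by $W'_{kl}$ thus changes each term by at most $2n\eps r^2\sqrt\beta=2D\eps r\sqrt\beta$. Since $r\ge8$, we have $2r\sqrt\beta<1/100$, and so
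\[
\langle T,Q\rangle\ge\frac\eps{2^{12}}\Big(\frac{D-1}{16D}-\frac1{100}\Big)\ge2^{-17}\eps .
\]
With (\ref{eq:outlocal}), this gives $\nu(Q)=\Omega(n\eps)=\Omega(n/\sqrt{\log n})$ using $n+1$ outputs and dimension $n^4$. For a general number of outputs, take $n$ to be the largest power of two below it.\hfill$\square$

\section{Appendix B: Upper bound for the outputs}

As in \cite{JPPVW}, let $\|T\|$ be the norm of $T$ as a real bilinear form on $\ell_\infty^N(\ell_1^M)$. That is, $\|T\|=\sup|\langle T,\alpha\otimes\beta\rangle|$ over real arrays with $\sum_a|\alpha^x_a|\le1$ and $\sum_b|\beta^y_b|\le1$ for all $x,y$. The first lemma is a version of the standard comparison between this norm and $\omega$ \cite{JP,DKLR}.

\begin{lem}\label{compare}
If $Q$ is quantum and $|\langle T,Q\rangle|\le c\|T\|$ for all $T$, then $\nu(Q)\le4c+3$.
\end{lem}

\begin{proof}
Let $\sigma$ be the one-party strategy that always outputs $1$, and put $(R\alpha)^x_a=\alpha^x_a-\sigma^x_a\sum_{a'}\alpha^x_{a'}$. If $\alpha$ is in the unit ball, with positive and negative parts $\alpha_\pm$, then $\sigma+R\alpha_+$ and $\sigma+R\alpha_-$ are conditional probability distributions whose difference is $R\alpha$. So $T'=T\circ(R\otimes R)$ satisfies $\|T'\|\le4\omega(T)$. Moreover,
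\[
(R\otimes R)Q=Q-\sigma\otimes Q_B-Q_A\otimes\sigma+\sigma\otimes\sigma ,
\]
and the last three distributions are local. Hence $|\langle T,Q\rangle|\le|\langle T',Q\rangle|+3\omega(T)\le(4c+3)\omega(T)$.
\end{proof}

For $T$ with $m$ outputs, let
\[
\Gamma(T)=\sup\Big|\sum_{a,b,x,y}T^{a,b}_{x,y}\langle u^x_a,v^y_b\rangle\Big|,
\]
where each family $(u^x_a)_{a\le m}$ and $(v^y_b)_{b\le m}$ is orthonormal in a common real Hilbert space. Let $\kappa_m\sim\sqrt{2\log m}$ be the expected maximum of the absolute values of $m$ independent standard Gaussians. The next proof combines Gaussian rounding, as used for constraint satisfaction problems \cite{KKT}, with the self-bounding step in the truncation proof of Grothendieck's inequality \cite{Vershynin}.

\begin{lem}\label{round}
$(\kappa_m-\sqrt2)\,\Gamma(T)\le m^2\|T\|$.
\end{lem}

\begin{proof}
Fix orthonormal families, and let $\gamma$ be a standard Gaussian vector in their span. Put $g^x_a=\langle\gamma,u^x_a\rangle$ and $h^y_b=\langle\gamma,v^y_b\rangle$. Let $\alpha^x_a=\sgn g^x_a$ if $a$ maximizes $|g^x_a|$, and $\alpha^x_a=0$ otherwise. Symmetry gives $\E[\alpha^x_a\gamma]=(\kappa_m/m)u^x_a$, and hence
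\[
\E[\alpha^x_ah^y_b]=\frac{\kappa_m}m\langle u^x_a,v^y_b\rangle .
\]
Split $h^y=\beta^y+\zeta^y$ with $\beta^y=\sqrt m\,h^y/|h^y|$, where $|\cdot|$ is the Euclidean norm. Almost surely $\sum_a|\alpha^x_a|=1$ and $\sum_b|\beta^y_b|\le m$, so $|\E\langle T,\alpha\otimes\beta\rangle|\le m\|T\|$.

For fixed $x$, the random variables $\alpha^x_a$ are orthogonal in $L_2$ and have norm $m^{-1/2}$. For fixed $y$, the $\zeta^y_b$ are orthogonal by sign symmetry. They have a common norm $\tau$, independent of $y$, with
\[
m\tau^2=\E(|h^y|-\sqrt m)^2\le\frac{\E(|h^y|^2-m)^2}m=2 .
\]
Applying the definition of $\Gamma$ in the Hilbert space $L_2$ gives $|\E\langle T,\alpha\otimes\zeta\rangle|\le(\sqrt2/m)\Gamma(T)$. We add the two estimates and take the supremum over the families, obtaining $(\kappa_m/m)\Gamma(T)\le m\|T\|+(\sqrt2/m)\Gamma(T)$. As $\Gamma(T)$ is finite, the lemma follows.
\end{proof}

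Now let $Q$ be quantum with $n$ outputs. For each input of each party, split every effect whose marginal probability is $q$ into $\max(1,\lceil nq\rceil)$ equal parts. After padding with zero effects, we obtain a quantum distribution $Q'$ with $m=2n$ outputs and all marginal probabilities at most $1/n$. Since $Q$ is recovered by locally merging outputs, $\nu(Q)\le\nu(Q')$.

By purification and Naimark's theorem, we may assume that $Q'$ comes from projective measurements on a pure state $\psi$. The vectors $(E^x_a\otimes\1)\psi$ are then orthogonal for fixed $x$ and have norm at most $n^{-1/2}$, and the same holds for Bob. Taking the real part of the inner product, and enlarging the space if some vectors vanish, we can write
\[
Q'(a,b|x,y)=s^x_at^y_b\langle u^x_a,v^y_b\rangle,\qquad0\le s^x_a,t^y_b\le n^{-1/2},
\]
with orthonormal families $u,v$. The array $(s^x_at^y_bT^{a,b}_{x,y})$ has norm at most $\|T\|/n$. When $\kappa_{2n}>\sqrt2$, Lemmas~\ref{round} and~\ref{compare} give
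\[
\nu(Q)\le\frac{16n}{\kappa_{2n}-\sqrt2}+3=O\Big(\frac n{\sqrt{\log n}}\Big).
\]
This completes the proof of Theorem~\ref{main}(ii).\hfill$\square$

\section{Appendix C: The number of inputs}

The building block is the ladder form \cite{ladder} of Hardy's paradox \cite{Hardy}. We use many copies of it so that the paradoxical event occurs almost certainly, a device also used in \cite{MV}.

\begin{proof}[Proof of Proposition~\ref{game}]
Identify the inputs of Alice and Bob with the two sides of $K_{N,N}$, and fix an integer $m$. For each simple cycle $C$ of this graph, fix a listing $v_1,\dots,v_\ell$ of its vertices in cyclic order. Here $\ell\ge4$ is even.

On input $v$, a party outputs one subset $S^C_v\subseteq\{1,\dots,m\}$ for each cycle $C$ through $v$. On inputs $(x,y)$, the parties win if every cycle $C$ containing the edge $xy$ passes the following test:
\[
\begin{array}{ll}
S^C_{v_j}\subseteq S^C_{v_{j+1}}&\text{if }\{x,y\}=\{v_j,v_{j+1}\},\ j<\ell,\\[3pt]
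S^C_{v_1}\not\subseteq S^C_{v_\ell}&\text{if }\{x,y\}=\{v_1,v_\ell\}.
\end{array}
\]
Inclusion is transitive, so no deterministic strategy wins on all the edges of a cycle. This proves (b).

For (a), the parties share, for each cycle $C$, a separate set of $m$ copies of $(|00\rangle+2|11\rangle)/\sqrt5$. Let $w_j$ be the unit vector proportional to $|0\rangle+2^j|1\rangle$. A party whose input is the $j$th vertex of $C$ measures each of the $m$ corresponding qubits in the basis $\{w_j,w_j^\perp\}$. It outputs the set of copies in which it found $w_j$.

Whichever party finds $w_j$, the other party's qubit is left in the state $w_{j+1}$. All inclusion tests are therefore passed with certainty. On the edge $v_1v_\ell$, each copy independently gives the results $(w_1,w_\ell^\perp)$ with probability
\[
\frac{17}{25}\,|\langle w_\ell^\perp,w_2\rangle|^2=\frac{(2^\ell-4)^2}{25(1+4^\ell)}>\frac1{50}.
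\]
One such copy is enough to pass the test. On any pair of inputs, the probability of losing is thus at most $(49/50)^m$ times the number of cycles. This is below $\delta$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Put $N=n$ and $w=(2N-1)/N^2$. A forest on $2N$ vertices has at most $2N-1$ edges. For uniform inputs, every LHV distribution therefore wins the game with a probability in $[0,w]$. Let $T$ be the winning probability minus $w/2$. This is a linear functional, because distributions are normalized. We have $\omega(T)\le w/2$ and $\langle T,Q\rangle\ge1-\delta-w/2$. Letting $\delta\to0$ gives $\nu_{\rm in}(N)\ge2/w-1$.

For the upper bound we use local models of the type introduced in \cite{MP}. Let $Q$ be any no-signalling distribution with $N$ inputs. For a pair $(x_0,y_0)$, define $L_{x_0,y_0}\in\Lc$ as follows. The hidden variable is a sample $(a_0,b_0)$ from $Q(\cdot,\cdot|x_0,y_0)$. On input $x_0$, Alice outputs $a_0$. On input $x\ne x_0$, she samples $a$ from $Q(\cdot,\cdot|x,y_0)$ conditioned on $b=b_0$. Bob acts symmetrically. Define $L'_{x_0,y_0}\in\Lc$ in the same way, except that on the inputs $x_0$ and $y_0$ the parties output fresh independent samples from their marginals.

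If $x=x_0$ or $y=y_0$, the first model gives $Q$ and the second gives $Q_A\otimes Q_B$. On all other input pairs the two models agree. Each pair $(x,y)$ falls in the first case for exactly $2N-1$ choices of $(x_0,y_0)$, so
\[
Q=Q_A\otimes Q_B+\frac1{2N-1}\sum_{x_0,y_0}\big(L_{x_0,y_0}-L'_{x_0,y_0}\big).
\]
Hence $\nu(Q)\le1+2N^2/(2N-1)=2/w+1$.
\end{proof}

\end{document}
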